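\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\newcommand{\re}{\mathbb R}
\newcommand{\cn}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hD}{\widehat D}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ri}{\operatorname{ri}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

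\begin{document}

\title{Affine processes on arbitrary closed state spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the affine processes on an arbitrary closed subset of a Euclidean space by necessary and sufficient conditions on their parameters. All of them are Feller processes, and their Fourier--Laplace transforms have no zeros. On a convex state space the diffusion coefficient defines a Jordan algebra, and the curvature of the boundary enters the drift condition through one constant vector. This extends the classification of Cuchiero, Keller-Ressel, Mayerhofer and Teichmann from irreducible symmetric cones to all closed convex sets. We also list the state spaces that carry a non-degenerate affine diffusion.
\end{abstract}

\subjclass[2020]{Primary 60J25; Secondary 17C50, 52A20}
\keywords{affine processes, Feller property, convex cones, Jordan algebras}

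\maketitle
\tableofcontents

\section{Introduction}

Affine processes are Markov processes whose Fourier--Laplace transform depends in an exponential-affine way on the starting point. They are widely used in finance and in the theory of branching processes. Which parameters give rise to such a process depends on the state space, and the answer has been found for one family of state spaces at a time. \citet{dfs} treated $\re_+^m\times\re^{n-m}$, \citet{cfmt} the positive semidefinite matrices, and \citet{sv2} diffusions on polyhedral and quadratic sets. \citet{ckmt} settled the irreducible symmetric cones. For general proper cones they obtained necessary conditions, and proved existence when there is no diffusion part. \citet{may} notes that even homogeneous cones were not fully understood.

On general state spaces, \citet{kst} and \citet{ct} proved that affine processes are regular. The latter paper leaves the Feller property open, and reports that \citet{veerman} proved it for a class of convex sets satisfying an analyticity condition. \citet{sv1} established the affine transform formula on convex sets, assuming moment conditions and well-posedness of the martingale problem. \citet{kl} described the structure of affine jump-diffusions on compact sets.

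The present article removes the restrictions on the state space.
\begin{itemize}
\item We give necessary and sufficient admissibility conditions on every closed set, with no moment assumptions and with killing and explosion allowed.
\item We prove that every affine process is Feller and that its Fourier--Laplace transform never vanishes.
\item On every closed convex set we put the drift condition in closed form. For a proper cone $K$, the necessary conditions of \citet{ckmt} become sufficient once the constant drift is required to lie in $b_a+K$, for an explicit vector $b_a$.
\item We give a normal form for convex state spaces together with their diffusion coefficients. In particular we find all closed sets that carry a non-degenerate affine diffusion. The question of the possible state spaces goes back to \citet[Section~12]{dfs}; the planar case was studied by \citet{gs}.
\end{itemize}

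Several ingredients come from earlier work. The boundary conditions (A1)--(A3) below are the affine case of the invariance conditions of \citet{abi} and \citet{aj}; we reprove them, since the latter paper assumes second moments. The use of the maximum principle for affine martingale problems, and of analytic functions to exclude zeros of the transform, is found in \citet{sv1}. Jump counters are due to \citet{kl}. That quadratic vector fields on tube domains lead to Jordan algebras and to Peirce decompositions of cones is known from the theory of Siegel domains; see \citet{rothaus}, \citet{kaup} and \citet{dorf}. We prove directly the version that we need.

Section~\ref{s:main} states the results. Section~\ref{s:gen} treats affine generators on closed sets, and Section~\ref{s:convex} derives the drift condition on convex sets. The classification is completed in Section~\ref{s:constr}, and the normal form is proved in Section~\ref{s:form}. Appendix~\ref{s:app} lists the facts on Jordan algebras that we use.

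\section{Definition and Main Results}\label{s:main}

Let $V$ be a Euclidean space of dimension $n$, with scalar product extended bilinearly to $V_\cn=V+\im V$. Let $D\subset V$ be a closed set with affine hull $V$. We write $\hD$ for its closed convex hull and put
\[
C=\{\xi: \hD+\xi\subset\hD\},\qquad H=C\cap(-C),\qquad W=H^\perp .
\]
Thus $C$ is the recession cone of $\hD$, and its dual cone $C^*$ spans $W$. The orthogonal projections of $x$ are $x_H$ and $x_W$. With $e_u(x)=e^{-\ip ux}$, let
\[
\cU_m=\{u\in V_\cn:\sup\nolimits_D|e_u|\le m\},\qquad \cU=\bigcup\nolimits_m\cU_m,\qquad \cU^\circ=\ri C^*+\im V .
\]
Then $\cU^\circ\subset\cU\subset C^*+\im V$. The following is the definition of \citet{ct}, up to the sign of $u$.

\begin{definition}[Affine process]\label{d:affine}
A time-homogeneous Markov process on $D$, with sub-stochastic kernels $p_t(x,\cdot)$ and semigroup $P_t$, is \emph{affine} if $t\mapsto p_t(x,\cdot)$ is weakly continuous for each $x$ and
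\[
P_te_u(x)=\Phi(t,u)\,e^{-\ip{\psi(t,u)}{x}}\qquad\text{for all }(t,u,x)\in\re_+\times\cU\times D,
\]
where $\psi$ is continuous on the part of each $\re_+\times\cU_m$ on which $\Phi\neq0$. Processes with the same kernels are identified.
\end{definition}

A \emph{parameter set} $(a,b,c,\nu)$ consists of affine maps $a,b,c$ from $V$ to the symmetric operators on $V$, to $V$ and to $\re$, and of L\'evy measures $\nu(x,\cdot)$, $x\in D$, that depend affinely on $x$. We require $a(x)\succeq0$ and $c(x)\ge0$ on $D$. With $\chi(\xi)=\xi1_{\{|\xi|\le1\}}$, its generator is
\begin{align*}
\cA f(x)={}&\tfrac12\Tr\big(a(x)\nabla^2f(x)\big)+\ip{b(x)}{\nabla f(x)}-c(x)f(x)\\
&+\int\big(f(x+\xi)-f(x)-\ip{\chi(\xi)}{\nabla f(x)}\big)\,\nu(x,d\xi).
\end{align*}
Define $F$ and $R$ by $\cA e_u(x)=-(F(u)+\ip{R(u)}{x})e_u(x)$. The \emph{generalized Riccati equations} are
\begin{equation}\label{e:ric}
\partial_t\phi=F(\psi),\quad\phi(0,u)=0,\qquad\partial_t\psi=R(\psi),\quad\psi(0,u)=u,
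\end{equation}
and the \emph{transform formula} is
\begin{equation}\label{e:tf}
P_te_u(x)=e^{-\phi(t,u)-\ip{\psi(t,u)}{x}},\qquad x\in D .
\end{equation}
We take the following result from \citet{ct} and \citet{kst}.

\begin{theorem}[Regularity]\label{t:reg}
Every affine process has a unique parameter set with the following property. For $u\in\cU$, the time $\sigma(u)=\inf\{t:\Phi(t,u)=0\}$ is positive, and on $[0,\sigma(u))$ formula \eqref{e:tf} holds with a solution of \eqref{e:ric} for which $\psi(t,u)\in\cU$.
\end{theorem}

Let $A$ and $B$ be the linear parts of $a$ and $b$. For $u\in V$ define a linear map $L_u$ on $V$ by
\[
\ip{L_uv}{z}=\ip{u}{A(z)v},\qquad v,z\in V .
\]
Let $\Pi_x$ be the orthogonal projection onto the range of $a(x)$. The inward normals at $x\in D$ are
\[
N_D(x)=\{u:\text{ for some }r\ge0,\ \ip u{y-x}+r|y-x|^2\ge0\text{ for all }y\in D\}.
\]
If $D$ is convex, one can take $r=0$.

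\begin{definition}[Admissible parameter set]
A parameter set is \emph{weakly admissible} if, for all $x\in D$ and $u\in N_D(x)$,
\begin{enumerate}
\item[(A1)] $\nu(x,\cdot)$ is concentrated on $D-x$;
\item[(A2)] $a(x)u=0$;
\item[(A3)] $\ip u\chi$ is $\nu(x,\cdot)$-integrable, and
\[
\ip u{b(x)}-\int\ip u{\chi(\xi)}\,\nu(x,d\xi)\ge\tfrac12\Tr(\Pi_xL_u).
\]
\end{enumerate}
It is \emph{admissible} if in addition
\begin{enumerate}
\item[(A4)] $\nu(x,\cdot)$ is concentrated on $C$ for all $x\in D$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:main}
Let $D$ be any closed set with affine hull $V$.
\begin{enumerate}
\item The parameter set of an affine process on $D$ is admissible. Every admissible parameter set belongs to exactly one affine process.
\item Every affine process on $D$ is a Feller process, and $C_c^\infty(V)|_D$ is a core for its generator. For every $u\in\cU$, formula \eqref{e:tf} holds for all $t\ge0$ with a solution of \eqref{e:ric}; in particular $\Phi$ has no zeros. For $u\in\cU^\circ$ this solution is unique and $\psi$ stays in $\cU^\circ$.
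\item The closure of $(\cA,C_c^\infty(V)|_D)$ generates a Feller semigroup on $C_0(D)$ if and only if the parameter set is weakly admissible. In that case \eqref{e:tf} holds for $u\in\cU^\circ$ as long as the solution of \eqref{e:ric} exists in $\cU^\circ$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (iii) follows from Lemma~\ref{l:pmp} and Proposition~\ref{p:feller}. Parts (i) and (ii) follow from Propositions~\ref{p:nec} and~\ref{p:exist}.
\end{proof}

\subsection{Convex State Spaces}

Let $D$ be convex. A boundary point $x$ is \emph{smooth} if $N_D(x)$ is a ray. We call $a$ \emph{tangent} to $D$ if it is positive semidefinite on $D$ and satisfies (A2).

\begin{theorem}\label{t:convex}
Let $D$ be convex.
\begin{enumerate}
\item If $a$ is tangent to $D$, there is a unique linear form $\tau$ on $W$ such that $L_uu=\tau(u)u$ for every normal $u$ at a smooth boundary point. Define $b_a\in W$ by
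\[
\ip{b_a}{u}=\tfrac12\big(\Tr L_u-\tau(u)\big),\qquad u\in W .
\]
\item A parameter set is admissible if and only if $a$ is tangent to $D$, \textup{(A4)} holds, and
\begin{equation}\label{e:drift}
\ip u{b(x)-b_a}\ge\int\ip u{\chi(\xi)}\,\nu(x,d\xi)\qquad\text{for all }x\in D,\ u\in N_D(x).
\end{equation}
Weak admissibility is equivalent to admissibility.
\end{enumerate}
\end{theorem}

\begin{proof}
See Propositions~\ref{p:tau} and~\ref{p:drift}.
\end{proof}

\begin{corollary}\label{c:cone}
Let $K$ be a proper generating closed convex cone, and write $\nu(x,\cdot)=m+\ip x\mu$. A parameter set belongs to an affine process on $K$ if and only if
\begin{enumerate}
\item $a(0)=0$, the measures $m$ and $\mu$ are concentrated on $K$, and $\int|\chi|\,dm<\infty$;
\item $A(x)u=0$ and $\ip u{Bx}\ge\int\ip u{\chi(\xi)}\ip x{\mu(d\xi)}$ for all $x\in K$, $u\in K^*$ with $\ip ux=0$;
\item $b(0)-\int\chi\,dm\in b_a+K$.
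\end{enumerate}
\end{corollary}

\begin{proof}
Here $C=K$ and $N_K(x)=K^*\cap x^\perp$. The conditions (A2) and \eqref{e:drift} at $(sx,u)$ are affine in $s\ge0$. They therefore hold if and only if they hold at $s=0$ and for the coefficient of $s$.
\end{proof}

With $0$ in place of $b_a$, these are the necessary conditions of \citet[Theorem~2.4]{ckmt}, where $L_uv$ is written $Q(u,v)$.

\subsection{The Possible State Spaces}

Consider the following data, in which any of the three spaces may be zero:
\begin{itemize}
\item a Euclidean Jordan algebra $J$ with unit $e$, scalar product $\tr(g\circ g')$ and cone of squares $K_J$, and Euclidean spaces $V_{1/2}$ and $V_0$;
\item a linear map $\rho$ from $J$ to the operators on $V_{1/2}$, with $\rho(e)=I$ and $\rho(g^2)=\rho(g)^2$;
\item a closed convex set $D_0\subset V_0$ with non-empty interior $\mathring D_0$;
\item an affine map $\Sigma$ from $V_0$ to the symmetric operators on $V_{1/2}$, positive definite on $\mathring D_0$, such that every $\Sigma(w)\rho(g)$ is symmetric.
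\end{itemize}
For $x=(y,z,w)$ and $v=(g,h,k)$ in $J\times V_{1/2}\times V_0$ put
\begin{equation}\label{e:model}
\begin{gathered}
\ip v{a(x)v}=\ip y{g^2}+\ip z{\rho(g)h}+\ip h{\Sigma(w)h},\\
D=\{x: w\in D_0,\ a(x)\succeq0\}.
\end{gathered}
\end{equation}

\begin{theorem}\label{t:form}
In \eqref{e:model}, $D$ is a closed convex set with non-empty interior, and $a$ is tangent to $D$. Conversely, let $a$ be tangent to a closed convex set $D$ that has non-empty interior and contains no line. Then $(D,a)$ has the form \eqref{e:model} in suitable affine coordinates, and
\[
\ip{b_a}{v}=\tfrac12\big(\Tr L(g)-\tr g\big)+\tfrac14\Tr\rho(g),
\]
where $L(g)$ is multiplication by $g$ in $J$.
\end{theorem}

\begin{corollary}\label{c:nondeg}
A closed set $D$ carries an affine process for which $a(x)$ is invertible at some $x\in D$ if and only if it is affinely isomorphic to
\[
\{(y,z)\in J\times V_{1/2}: y-q(z)\in K_J\}\times\re^l,\qquad\ip{q(z)}{g}=\tfrac14\ip z{\rho(g)z},
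\]
for some $l\ge0$ and some $J$ and $\rho$ as above with all $\rho(g)$ symmetric.
\end{corollary}

Both statements are proved in Section~\ref{s:form}. We do not give a list of the non-convex state spaces of degenerate processes; for these, admissibility is decided by the pointwise conditions (A1)--(A4).

\subsection{Discussion of the Admissibility Conditions}

\subsubsection{Drift}
On an irreducible symmetric cone of rank $r$ and Peirce invariant $d$, one has $L_uu=4P(u)\alpha$ for some $\alpha$ in the cone, where $P$ is the quadratic representation \citep[Theorem~2.12]{ckmt}. Then $\tau(u)=4\ip u\alpha$ and $\Tr L_u=\frac{4n}{r}\ip u\alpha$. Hence $b_a=d(r-1)\alpha$, and Corollary~\ref{c:cone} gives back the classification in that paper. On $\re_+^m\times\re^{n-m}$ one finds $b_a=0$.

\subsubsection{Diffusion}
Theorem~\ref{t:form} contains the dual Vinberg cone: take $J=\re$, $V_{1/2}=\re^2$, $D_0=\re_+^2$ and $\Sigma(w)=\operatorname{diag}(w_1,w_2)$. By contrast, the cone $K$ over a square carries no affine diffusion. Each $L_v$ generates automorphisms of $K^*$ (see \eqref{e:flow}), so it preserves the four extreme rays and is scalar. Then $L_vu=L_uv$ forces $a=0$. The polyhedral example in the first arXiv version of \citet[Section~2.3]{ckmt} is thus not affine. Indeed, the covariation of its first two coordinates has density $4(y_3+B_3)^2$, which is not a function of the state.

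\subsubsection{Jumps}
The pure death process on $\mathbb N_0$ is weakly admissible but violates (A4). Its generating function $(1-e^{-t}+e^{-t}z)^x$ can vanish for $x=1$ but not for $x=0$, so it is not affine in the sense of Definition~\ref{d:affine}. Such processes are affine in the wider sense of \citet{kl}, and they are covered by Theorem~\ref{t:main}(iii).

\section{Affine Generators on Closed Sets}\label{s:gen}

Constants whose value does not matter are denoted by $\kappa$. Fix an affine basis $x_0,\dots,x_n\in D$ and put $\bar\nu=\sum_j\nu(x_j,\cdot)$. The maps $a,c,\nu$ are nonnegative on $\hD$. Hence their linear parts are nonnegative on $C$ and vanish on $H$, and
\begin{equation}\label{e:growth}
|a(x)|+c(x)\le\kappa(1+|x_W|),\qquad\nu(x,\cdot)\le\kappa(1+|x_W|)\,\bar\nu .
\end{equation}
For $p$ in a compact subset of $\ri C^*$ there is $\delta>0$ with
\begin{equation}\label{e:coerc}
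\ip px\ge\delta|x_W|-\kappa,\qquad x\in\hD ,
\end{equation}
because the limiting directions of unbounded sequences in $\hD\cap W$ lie in $C\cap W$. Under (A1) the same bound holds $\bar\nu$-almost everywhere. So $F$ and $R$ are continuous on $\cU^\circ$ and locally Lipschitz in $u_W$.

\subsection{The Maximum Principle}

Let $\gamma^v_s$ be the flow of the affine vector field $x\mapsto a(x)v$. By \citet{bony}, a closed set is invariant under the flow of a Lipschitz vector field that is orthogonal to all its normals. Thus (A2) implies
\begin{equation}\label{e:flow}
\gamma^v_s(D)=D\qquad\text{for all }v\in V,\ s\in\re .
\end{equation}
The \emph{positive maximum principle} says that $\cA f(x)\le0$ whenever $f\in C_c^\infty(V)$, $x\in D$ and $f(x)=\sup_Df\ge0$. It implies that $\cA f|_D$ depends only on $f|_D$.

\begin{lemma}\label{l:pmp}
The positive maximum principle is equivalent to weak admissibility.
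\end{lemma}

\begin{proof}
Fix $x\in D$. Take an orthogonal basis $(v_i)$ of the range of $a(x)$ consisting of eigenvectors, scaled so that $z_i=a(x)v_i$ satisfies $\ip{v_i}{z_i}=1$. Then
\[
\Tr(a(x)\nabla^2\varphi)=\sum_i\nabla^2\varphi(z_i,z_i),\qquad\Tr(\Pi_xL_u)=\sum_i\ip u{A(z_i)v_i}.
\]

Assume (A1)--(A3), and let $\varphi\in C_c^\infty(V)$ satisfy $\varphi(x)=\inf_D\varphi\le0$. Then $u=\nabla\varphi(x)\in N_D(x)$. By \eqref{e:flow}, $s\mapsto\varphi(\gamma_s^{v_i}x)$ is minimal at $0$, so $\nabla^2\varphi(x)(z_i,z_i)+\ip u{A(z_i)v_i}\ge0$. Summing over $i$ and using (A3) and (A1), we get
\[
\cA\varphi(x)\ge\int(\varphi(x+\xi)-\varphi(x))\,\nu(x,d\xi)-c(x)\varphi(x)\ge0 .
\]

Conversely, assume the maximum principle. Nonnegative test functions supported outside $D$ give (A1). Let $\varphi$ be smooth, $\varphi\ge0$ on $D$, $\varphi(x)=0$ and $\nabla\varphi(x)=u$. After multiplying by a cutoff we may assume that $\varphi$ has compact support. For $\varphi_k=(1-e^{-k\varphi})/k$ we have
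\[
0\le\cA\varphi_k(x)=\cA\varphi(x)-\tfrac k2\ip u{a(x)u}-\int(\varphi-\varphi_k)(x+\xi)\,\nu(x,d\xi).
\]
Let $k\to\infty$. By monotone convergence, $a(x)u=0$ and $\int\varphi(x+\xi)\nu(x,d\xi)\le\cA\varphi(x)$. Hence $\ip u\chi$ is integrable, and
\begin{equation}\label{e:test}
\tfrac12\Tr(a(x)\nabla^2\varphi(x))+\ip u{b(x)}-\int\ip u{\chi(\xi)}\,\nu(x,d\xi)\ge0 .
\end{equation}
Given $u\in N_D(x)$, this applies to $\varphi_0(y)=\ip u{y-x}+r|y-x|^2$. So (A2) and \eqref{e:flow} hold.

Now let $\Gamma(y)=\gamma_1^{v(y)}(y)$ with $v(y)=-a(x)^+(y-x)$, where $a(x)^+$ is the pseudoinverse. The map $\Gamma$ sends $D$ into $D$, fixes $x$, and has derivative $I-\Pi_x$ at $x$. Moreover,
\[
\Gamma(x+sz_i)=\gamma^{v_i}_{-s}(x+sz_i)=x-\tfrac{s^2}2A(z_i)v_i+O(s^3).
\]
Thus $\varphi(y)=\varphi_0(\Gamma(y))$ has $\nabla\varphi(x)=u$ and $\Tr(a(x)\nabla^2\varphi(x))=-\Tr(\Pi_xL_u)$. For this function, \eqref{e:test} is (A3).
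\end{proof}

\subsection{The Feller Property}

In this subsection the parameter set is weakly admissible. For $f\in C_c^\infty(V)$ the function $\cA f$ is continuous, and equals $\int f(x+\xi)\nu(x,d\xi)$ for large $x$. By \eqref{e:coerc} this integral vanishes unless $|x_W|\le\kappa$. By \eqref{e:growth} it is then at most $\kappa\bar\nu(|\xi|\ge|x|-\kappa)$ in absolute value. Hence $\cA f\in C_0(D)$.

We use two results of \citet[Theorems~4.5.4 and~4.2.2]{ek} on densely defined operators in $C_0(D)$ that satisfy the positive maximum principle. First, the martingale problem has, for each starting point, a c\`adl\`ag solution $X$ in the one-point compactification $D\cup\{\Delta\}$. Second, if $1-\cA$ has dense range, then the closure of $\cA$ generates a Feller semigroup. Functions on $D$ are set to $0$ at $\Delta$. For a solution of \eqref{e:ric} we write
\[
f_s=e^{-\phi(s,u)}e_{\psi(s,u)},\qquad\text{so that }\partial_sf_s=\cA f_s .
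\]

\begin{lemma}\label{l:bounded}
Suppose that $c=0$ and that $\bar\nu$ is concentrated on the closed unit ball, so that $F$ and $R$ are entire. Let $T>0$. There are $\varepsilon>0$ and a neighborhood of $0$ in $V_\cn$ such that every solution $X$ started at any $x\in D$ satisfies, for $t\le T$:
\begin{enumerate}
\item $X_t\in D$ almost surely, and $\E e^{2\varepsilon|X_t|}\le e^{1+|x|}$;
\item $\E e_u(X_t)=f_t(x)$ for $u$ in that neighborhood;
\item $\frac{d}{dt}\E X_t=b(\E X_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_k$ be the exit time from the closed ball of radius $k>|x|$. Take a test function $0\le\zeta\le1$ that equals $1$ exactly on the closed ball of radius $k+1$. Then $\cA\zeta=0$ on the ball of radius $k$, so $|X_{t\wedge T_k}|\le k+1$ almost surely. Hence Dynkin's formula holds up to $T_k$ for all smooth functions.

Let $\omega(x)=(1+|x|^2)^{1/2}$. Then $\cA e^{\theta\omega}\le\kappa\theta\omega e^{\theta\omega}$ for $0<\theta\le1$. With $\theta(t)=e^{-\kappa t}$ it follows that $\E\exp(\theta(t\wedge T_k)\omega(X_{t\wedge T_k}))\le e^{\omega(x)}$. This gives $T_k\to\infty$ and (i), with $2\varepsilon=\theta(T)$. Since $R(0)=0$, we have $|\psi(s,u)|\le\varepsilon$ on $[0,T]$ for small $u$. The martingales $f_{t-s}(X_s)$ stopped at $T_k$ are then bounded in $L^2$, uniformly in $k$, which gives (ii). The same argument applied to linear functions gives (iii).
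\end{proof}

For $0<\eta\le1$ put $b^\eta(x)=b(x)-\int_{\eta<|\xi|\le1}\xi\,\nu(x,d\xi)$. The parameter set $(a,b^\eta,0,\nu1_{\{|\xi|\le\eta\}})$ is again weakly admissible. By Lemma~\ref{l:bounded}(iii), the forward flow of $b^\eta$ maps $D$ into $\hD$. Being affine, it leaves $\hD$ invariant. Therefore
\begin{equation}\label{e:hull}
\ip u{b^\eta(x)}\ge0\qquad\text{for all }x\in\hD,\ u\in N_{\hD}(x).
\end{equation}
Taking $\eta=1$ shows also that $e^{tB}C\subset C$ for $t\ge0$, and so $BH\subset H$. With $B_H=B|_H$ we obtain $R(u)_H=B_H^\top u_H$.

Thus $\psi_H$ solves a linear equation, and $\psi_W$ then solves a locally Lipschitz one. For $u\in\cU^\circ$, \eqref{e:ric} has a unique maximal solution with $\psi$ in $\cU^\circ$. Its lifetime $t_*(u)$ is bounded away from $0$ on compact subsets of $\cU^\circ$.

\begin{proposition}\label{p:feller}
The closure of $\cA$ generates a Feller semigroup, and \eqref{e:tf} holds for $u\in\cU^\circ$ and $t<t_*(u)$.
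\end{proposition}

\begin{proof}
Fix $u\in\cU^\circ$ and $t<t_*(u)$. Let $\zeta_k(x)=\zeta(x/k)$, where $\zeta\in C_c^\infty(V)$ equals $1$ near $0$. For $s\le t$ and $\psi=\psi(s,u)$, the difference $\cA(\zeta_kf_s)-\zeta_k\cA f_s$ equals $f_s$ times
\begin{multline*}
\tfrac12\Tr(a\nabla^2\zeta_k)+\ip{b-a\psi}{\nabla\zeta_k}\\
+\int\Big(\big(\zeta_k(x+\xi)-\zeta_k(x)\big)e^{-\ip\psi\xi}-\ip{\chi(\xi)}{\nabla\zeta_k(x)}\Big)\nu(x,d\xi).
\end{multline*}
The product $|b||\nabla\zeta_k|$ is bounded uniformly in $k$. By \eqref{e:growth} and \eqref{e:coerc}, the displayed expression is at most $\kappa(1+|x_W|)$ in modulus, while $|f_s|\le\kappa e^{-\delta|x_W|}$. Hence the difference tends to $0$ boundedly and pointwise on $[0,t]\times D$.

This has two consequences. First, apply Dynkin's formula to $\zeta_kf_{t-s}$ and let $k\to\infty$. Every solution started at $x$ then satisfies
\begin{equation}\label{e:local}
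\E e_u(X_t)=f_t(x).
\end{equation}
Second, let $\lambda$ be a finite signed measure on $D$ that annihilates the range of $1-\cA$. Differentiating $\int\zeta_kf_s\,d\lambda$ in $s$ and letting $k\to\infty$ gives
\begin{equation}\label{e:annih}
\int f_t\,d\lambda=e^t\int e_u\,d\lambda .
\end{equation}

It remains to show that $\lambda=0$. For $q\in H$ let $\lambda^q$ be the image of $e^{-\im\ip qx}\lambda(dx)$ under $x\mapsto x_W$, and put $q(s)=e^{sB_H^\top}q$. Fix $q\in H$, $T>0$, and an open ball $O$ of $W$ with closure in $\ri C^*$. Choose $h>0$ such that $T/h$ is an integer and $t_*(p+\im q(s))>h$ for all $p\in O$ and $s\le T$. For a finite sum $G=\sum_j\beta_je_{p_j}$ with $p_j\in O$, put
\[
G_h(x)=\sum_j\beta_j\exp\big(-\phi(h,p_j+\im q)-\ip{\psi(h,p_j+\im q)_W}{x}\big).
\]
Both $G$ and $G_h$ are functions of $x_W$. By \eqref{e:local}, $|G_h(x)|=|\E[e^{-\im\ip q{X_h}}G(X_h)]|\le\sup_D|G|$ for $x\in D$. By \eqref{e:annih},
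\[
e^h\int G\,d\lambda^q=\int G_h\,d\lambda^{q(h)} .
\]
The functions $G$ are dense in $C_0(\hD\cap W)$, by the uniqueness theorem for Laplace transforms. So $e^h\|\lambda^q\|\le\|\lambda^{q(h)}\|$ in total variation. Iterating, $e^T\|\lambda^q\|\le\|\lambda^{q(T)}\|\le\|\lambda\|$. As $T$ is arbitrary, $\lambda^q=0$ for all $q\in H$. Thus the Fourier transform of $\lambda$ vanishes, and $1-\cA$ has dense range. The resulting Feller process solves the martingale problem, so \eqref{e:local} gives \eqref{e:tf}.
\end{proof}

\subsection{Jump Counters}

The next lemma adapts an argument of \citet[Section~4]{kl} to unbounded sets.

\begin{lemma}\label{l:counter}
Suppose that \textup{(A1)} holds and \textup{(A4)} fails. Then there are an affine function $\ell$ with $\ell(D)\subset\mathbb N_0$ and points $y_0,y_1\in D$ such that $\ell(y_0)=0$, $\ell(y_1)=1$ and $\nu(y_1,\{\xi:\ell(y_1+\xi)=0\})>0$. In particular, $D$ is not convex.
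\end{lemma}

\begin{proof}
Write $\nu(x,d\xi)=\ell_\xi(x)\bar\nu(d\xi)$, with $\ell_\xi$ affine and not identically zero. Apply (A1) on a countable dense subset of $D$. For $\bar\nu$-almost every $\xi$ we find that $\ell_\xi\ge0$ on $D$, and that $x+\xi\in D$ whenever $x\in D$ and $\ell_\xi(x)>0$.

Take such a $\xi\notin C$. The set $\hD$ contains no half-line with direction $\xi$. So for every $x\in D$ the sequence $x,x+\xi,x+2\xi,\dots$ reaches a zero of $\ell_\xi$ before leaving $D$. Hence $\ell_\xi$ is a positive multiple of an affine function $\ell$ that maps $D$ into $\mathbb N_0$, takes the values $0$ and $1$ on $D$, and satisfies $\ell(x+\xi)=\ell(x)-1$. Only countably many affine functions are integer-valued on $D$. Since $\bar\nu(V\setminus C)>0$, one of them occurs for a set of $\xi$ of positive $\bar\nu$-measure. This function has the required properties.
\end{proof}

\section{Parameter Conditions on Convex Sets}\label{s:convex}

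Until Proposition~\ref{p:drift}, $D$ is convex and $a$ is tangent to $D$.

\subsection{The Jordan Algebra of a Diffusion Coefficient}

For affine functions $f,g$ on $V$ define the affine function
\[
(f\circ g)(x)=\ip{\nabla f}{a(x)\nabla g},\qquad f^2=f\circ f .
\]
Let $\mathcal P$ be the cone of affine functions that are nonnegative on $D$. It is closed, contains no line, and contains all squares. Its span $\cW$ consists of the affine functions with gradient in $W$, and all products lie in $\cW$. Write $\Lambda_g$ for multiplication by $g$ on $\cW$. Since $\nabla(g\circ f)=L_{\nabla g}\nabla f$ and $\Lambda_g1=0$, the maps $\Lambda_g$ and $L_{\nabla g}$ have the same non-zero eigenvalues, with multiplicities.

Let $\fg$ be the Lie algebra of linear maps $T$ on $\cW$ with $T1=0$ and $e^{sT}\mathcal P=\mathcal P$ for all $s\in\re$. Each such $e^{sT}$ is composition with an affine automorphism of $D$. By \eqref{e:flow}, $\Lambda_g\in\fg$ for every affine $g$.

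Let $\mathcal E$ be the set of non-zero $f\in\mathcal P$ that vanish at a smooth boundary point. It is invariant under $e^{sT}$ for $T\in\fg$. We need two facts from \citet{rock}.
\begin{enumerate}
\item[(C1)] $D$ is the intersection of the half-spaces $\{f\ge0\}$, $f\in\mathcal E$ (Theorem~18.8). Hence every element of $\mathcal P$ is a finite sum of elements of $\overline{\mathcal E}$ and a nonnegative constant.
\item[(C2)] For $x\in\partial D$, the convex cone $N_D(x)$ is generated by the limits of unit normals at smooth points $x_k\to x$ (Theorem~25.6, applied to the gauge of $D$ about an interior point).
\end{enumerate}

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item If $T\in\fg$ and $T^2=0$, then $T=0$.
\item If $T\in\fg$ and $f\in\mathcal P$ vanishes at $x\in D$, then $(Tf)(x)=0$.
\item If $f\in\mathcal E$, then $f^2=\lambda f$ for some $\lambda\ge0$. The map $U_f=2\Lambda_f^2-\Lambda_{f^2}$ has range in $\re f$, and the eigenvalues of $\Lambda_f$ lie in $\{0,\lambda/2,\lambda\}$.
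\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $f\in\mathcal P$ the line $f+sTf=e^{sT}f$ lies in $\mathcal P$, so $Tf=0$.

(ii) The function $s\mapsto(e^{sT}f)(x)$ is minimal at $0$.

(iii) If $f$ vanishes at the smooth point $x$, so does $f^2\in\mathcal P$. Hence $f^2=\lambda f$ with $\lambda\ge0$. The same holds for $f_s=e^{s\Lambda_g}f$, say $f_s^2=\lambda(s)f_s$, and evaluation at an interior point shows that $\lambda(s)$ is smooth. Differentiating at $0$ gives $U_fg=\lambda'(0)f$. Thus $(\Lambda_f-\lambda)(2\Lambda_f-\lambda)\Lambda_f=0$.
\end{proof}

\begin{proposition}
$(\cW,\circ)$ is a Jordan algebra.
\end{proposition}

\begin{proof}
Fix $g\in\cW$ and put $\Lambda'_h=[\Lambda_h,\Lambda_g]+\Lambda_{g\circ h}\in\fg$. The product $h*k=\Lambda_h'k$ is commutative, and $h*h=U_hg$. Let $S$ be the symmetric trilinear map with
\[
S(h,h,h)=h\circ(h*h)-h*h^2 .
\]
Differentiation gives $3S(h,h,\cdot)=\Lambda_{h*h}-\Lambda'_{h^2}+2[\Lambda_h,\Lambda_h']$. So $S(h,k,\cdot)\in\fg$ for all $h,k$.

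Let $f\in\mathcal E$. Both $f^2$ and $f*f$ are multiples of $f$, so $S(f,f,f)=0$. Differentiating along $e^{sT}f$ gives $S(f,f,Tf)=0$ for $T\in\fg$. With $T=S(f,h,\cdot)$ this says $S(f,f,\cdot)^2h=0$. By Lemma~\ref{l:basic}(i), $S(f,f,\cdot)=0$ for all $f\in\mathcal E$.

Differentiating once more gives $S(f,Tf,\cdot)=0$. With $T=S(h,k,\cdot)$ we get $S(f,h,\cdot)^2k=0$, so $S(f,h,\cdot)=0$. Also $S(1,\cdot,\cdot)=0$, and $\mathcal E\cup\{1\}$ spans $\cW$. Hence $S=0$.

As $g$ was arbitrary, this means that, with $h^3=h\circ h^2$,
\begin{equation}\label{e:cubic}
\Lambda_{h^3}+2\Lambda_h^3=2\Lambda_h\Lambda_{h^2}+\Lambda_{h^2}\Lambda_h .
\end{equation}
Applying \eqref{e:cubic} to $h$ gives $h^2\circ h^2=h\circ h^3$. The derivative of this identity is $4\Lambda_{h^2}\Lambda_h=\Lambda_{h^3}+\Lambda_h\Lambda_{h^2}+2\Lambda_h^3$. Comparison with \eqref{e:cubic} yields $[\Lambda_h,\Lambda_{h^2}]=0$.
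\end{proof}

By Lemma~\ref{l:basic}(iii) and (C1), $\Tr\Lambda_f\ge0$ on $\mathcal P$. So the form $\Tr\Lambda_{f\circ g}$ is positive semidefinite. By (J1) in the appendix, its null space is the radical $\cR$, and $\cW/\cR$ is a Euclidean Jordan algebra. Let $\pi$ be the quotient map and put $\tau(f)=\tr\pi(f)$. Since $1\in\cR$, we may also regard $\tau$ as a linear form on $W$.

\begin{proposition}\label{p:tau}
For $f\in\overline{\mathcal E}$ we have $f^2=\tau(f)f$ and $\tau(f)\ge0$. Consequently Theorem~\ref{t:convex}\textup{(i)} holds.
\end{proposition}

\begin{proof}
By continuity it suffices to take $f\in\mathcal E$, with $f^2=\lambda f$. If $\lambda=0$, then $f\in\cR$ and $\tau(f)=0$. Otherwise $p=f/\lambda$ is an idempotent with $\Tr\Lambda_{p^2}\ge1$, so $\pi(p)\ne0$. If $\pi(p)\circ g=g$, then $g=U_{\pi(p)}g\in\re\pi(p)$. Hence $\pi(p)$ is primitive, and $\tau(p)=1$. Finally, $\tau$ is unique because the gradients of the elements of $\mathcal E$ span $W$.
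\end{proof}

\subsection{The Drift Condition}

\begin{lemma}\label{l:trace}
For $x\in D$ and $u\in N_D(x)$ we have $\frac12\Tr(\Pi_xL_u)\le\ip{b_a}u$, with equality if $x$ is smooth.
\end{lemma}

\begin{proof}
Let $f=\ip u{\cdot-x}\in\mathcal P$, and let $g,g'$ be affine with gradients $v,v'$. Then $(\Lambda_{g'}\Lambda_gf)(x)=\ip{v'}{a(x)L_uv}$. By Lemma~\ref{l:basic}(ii) applied to $[\Lambda_{g'},\Lambda_g]$, the operator $a(x)L_u$ is symmetric. So $\ker a(x)$ is invariant under $L_u$, and
\[
\Tr(\Pi_xL_u)=\Tr L_u-\Tr\big(L_u|_{\ker a(x)}\big).
\]
We must compare the last trace with $\tau(u)$. Both are linear in $u$, so we may assume that $u$ is one of the limits in (C2). Then all eigenvalues of $L_u$ are nonnegative, and $u\in\ker a(x)$ is an eigenvector with eigenvalue $\tau(u)$. This proves the inequality.

If $x$ is smooth and $v\in\ker a(x)$, then $\gamma_s^v$ fixes $x$ and hence preserves the ray $N_D(x)$. So $L_uv=L_vu\in\re u$, and the trace on $\ker a(x)$ equals $\tau(u)$.
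\end{proof}

\begin{proposition}\label{p:drift}
Theorem~\ref{t:convex}\textup{(ii)} holds.
\end{proposition}

\begin{proof}
On a convex set, (A4) implies (A1), and the converse holds by Lemma~\ref{l:counter}. Assume these conditions and (A2). Since $N_D(x)\subset C^*$, the integrand in \eqref{e:drift} is nonnegative. Thus \eqref{e:drift} implies (A3) by Lemma~\ref{l:trace}.

Conversely, (A3) and Lemma~\ref{l:trace} give $\ip u{b^\eta(x)-b_a}\ge0$ at smooth points, for each $\eta\in(0,1]$. This inequality is continuous in $(x,u)$ and linear in $u$. By (C2) it holds for all $x\in D$ and $u\in N_D(x)$. Letting $\eta\downarrow0$ gives \eqref{e:drift}.
\end{proof}

\begin{corollary}\label{c:hull}
If $(a,b,c,\nu)$ is admissible on a closed set $D$, then $a$ is tangent to $\hD$, and $(a,b+b_a,c,\nu)$ is admissible on $\hD$.
\end{corollary}

\begin{proof}
The affine maps $\gamma_s^v$ preserve $D$ and hence $\hD$, so $a$ is tangent to $\hD$. Letting $\eta\downarrow0$ in \eqref{e:hull} gives \eqref{e:drift} for $b+b_a$.
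\end{proof}

\section{Construction of Affine Processes}\label{s:constr}

\subsection{Necessity of the Conditions}

\begin{proposition}\label{p:nec}
The parameter set of an affine process is admissible.
\end{proposition}

\begin{proof}
By Theorem~\ref{t:reg}, $t^{-1}(P_te_u-e_u)(x)\to\cA e_u(x)$ for $u\in\im V$ as $t\downarrow0$. So $t^{-1}(1-p_t(x,D))\to c(x)$. Moreover, the compound Poisson laws with jump measures $t^{-1}p_t(x,x+\cdot)$ converge to the infinitely divisible law with triplet $(a(x),b(x),\nu(x,\cdot))$. By the convergence criterion for triplets \citep[Theorem~8.7]{sato} and Taylor's formula,
\begin{equation}\label{e:pointwise}
t^{-1}(P_tf-f)(x)\to\cA f(x)\qquad\text{for all bounded smooth }f .
\end{equation}
Hence the positive maximum principle holds, and so do (A1)--(A3).

Suppose that (A4) fails, and take $\ell,y_0,y_1$ from Lemma~\ref{l:counter}. Apply \eqref{e:pointwise} at $y_1$ to a bump function of $\ell$ centered at $0$. For small $t>0$ this gives $p_t(y_1,\{\ell=0\})>0$. By stochastic continuity we also have $p_t(y_i,\{\ell=i\})>\frac12$ for $i=0,1$. Put $G_i(z)=\int z^{\ell(\xi)}p_t(y_i,d\xi)$.

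By Rouch\'e's theorem, $G_1$ has a zero $z_0$ in the open unit disc, whereas $G_0$ has none. Also $z_0\ne0$, because $G_1(0)>0$. Then $z_0^{\ell}$ is a non-zero multiple of $e_u$ for some $u\in\cU$. So $P_te_u(y_1)=0\neq P_te_u(y_0)$, which contradicts Definition~\ref{d:affine}.
\end{proof}

\subsection{The Generalized Riccati Equations}

\begin{lemma}\label{l:tube}
In the setting of Lemma~\ref{l:bounded}, let $D$ be convex, and put $\mathcal T=\cU+\{w\in V_\cn:|w|<\varepsilon\}$. For every $v\in\mathcal T$, equation \eqref{e:ric} has a solution on $[0,T]$, and \eqref{e:tf} holds for it.
\end{lemma}

\begin{proof}
The set $O=\{z\in\cn:zv\in\mathcal T\}$ is open and convex, and contains $0$ and $1$. By Lemma~\ref{l:bounded}(i), $G_x(t,z)=P_te_{zv}(x)$ is continuous on $[0,T]\times O$ and holomorphic in $z$, with $G_x(t,0)=1$.

Fix $t$, and consider the meromorphic function $h_x=\partial_zG_x/G_x$. For $z$ near $0$ it is affine in $x$, by Lemma~\ref{l:bounded}(ii). By the identity theorem it is affine in $x$ throughout $O$. Its residue at any point is therefore an integer-valued affine function on the convex set $D$, and so is constant. Hence $k_j=h_{x_j}-h_{x_0}$ is holomorphic on $O$.

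The functions $k_j$ are jointly continuous in $(t,z)$. To see this near $(t_0,z_0)$, apply Cauchy's formula on a small circle around $z_0$ on which no $G_{x_i}(t_0,\cdot)$ vanishes. Define $\Psi(t,z)\in V_\cn$ by
\[
\ip{\Psi(t,z)}{x_j-x_0}=-\int_0^zk_j(t,z')\,dz',\qquad j=1,\dots,n .
\]
For small $z$ we have $\Psi(t,z)=\psi(t,zv)$. Thus the identities
\begin{gather*}
\Psi(t,z)=zv+\int_0^tR(\Psi(s,z))\,ds,\\
G_x(t,z)=\exp\Big(-\int_0^tF(\Psi(s,z))\,ds-\ip{\Psi(t,z)}x\Big)
\end{gather*}
hold near $z=0$. All terms are holomorphic on $O$, so they hold at $z=1$.
\end{proof}

\begin{proposition}\label{p:global}
Let the parameter set be admissible. Then $t_*(u)=\infty$ for all $u\in\cU^\circ$. Moreover, $(\phi,\psi)$ is bounded on $[0,T]\times\mathcal B$ for every $T$ and every bounded set $\mathcal B\subset\cU^\circ\cap\cU_m$.
\end{proposition}

\begin{proof}
By (A4), $F$ and $R$ are continuous on $C^*+\im V$, so it suffices to control $\psi$. Adding a constant to $b$ does not change $R$. By Corollary~\ref{c:hull} we may therefore assume that $D$ is convex. Let $F_0,R_0,\phi_0,\psi_0,P^0_t$ belong to $(a,b,0,\nu1_{\{|\xi|\le1\}})$, and put $F_1=F-F_0$, $R_1=R-R_0$. Then
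\[
F_1(u)+\ip{R_1(u)}x=c(x)+\int_{|\xi|>1}(1-e^{-\ip u\xi})\,\nu(x,d\xi),
\]
so $F_1$ and $R_1$ are bounded on $C^*+\im V$.

\emph{Step 1: the solution stays bounded.} Fix $u\in\mathcal B$, $x\in D$ and $t<t_*(u)\wedge T$. Take $\varepsilon$ and $\mathcal T$ from Lemma~\ref{l:tube}. For $s\le t$ and $v\in\mathcal T$ put
\[
G_s(v)=\phi(s,u)+\phi_0(t-s,v)+\ip{\psi_0(t-s,v)}x,\qquad\Theta(s)=G_s(\psi(s,u)).
\]
The function $G_s$ is holomorphic. Writing $\psi=\psi(s,u)$, the flow property of $(\phi_0,\psi_0)$ gives
\[
\Theta'(s)=F_1(\psi)+DG_s(\psi)R_1(\psi).
\]
By Proposition~\ref{p:feller}, $|f_s|\le m$ on $D$. For $|w|<\varepsilon$, Lemmas~\ref{l:tube} and~\ref{l:bounded} therefore give
\[
|e^{-G_s(\psi+w)}|=|P^0_{t-s}(f_se_w)(x)|\le me^{1+|x|}=:e^M .
\]
So $G_s+M$ has nonnegative real part on the ball of radius $\varepsilon$ around $\psi$. Carath\'eodory's inequality yields $|DG_s(\psi)|\le\frac2\varepsilon(\Re\Theta(s)+M)$. Hence $|\Theta'|\le\kappa(1+|\Theta|)$.

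The value $\Theta(0)$ is bounded uniformly in $t$ and $u$, because $\overline{\mathcal B}$ is a compact subset of $\mathcal T$. By Gronwall's inequality the same is true of $\Theta(t)=\phi(t,u)+\ip{\psi(t,u)}x$. Taking $x=x_0,\dots,x_n$ shows that $\psi(t,u)$ is bounded uniformly in $t<t_*(u)\wedge T$ and $u\in\mathcal B$.

\emph{Step 2: the solution stays away from the boundary.} If $C=H$, then $\cU^\circ$ has no relative boundary. Otherwise put $p(t)=\Re\psi(t,u)$ and
\[
\delta(t)=\min\{\ip{p(t)}\xi:\xi\in C\cap W,\ |\xi|=1\}>0 .
\]
This function is Lipschitz. For almost every $t$ we have $\delta'=\ip{p'}\xi$, where $\xi$ is a minimizer. The point $\tilde p=p-\delta\xi$ lies in $C^*$ and is orthogonal to $\xi$.

By Lemma~\ref{l:tube}, $\psi_0(s,\cdot)$ maps $\ri C^*$ into $C^*$. By continuous dependence, $\psi_0(s,\tilde p)\in C^*$ for small $s\ge0$. Hence $\ip{R_0(\tilde p)}\xi\ge0$. The linear parts of $a,c,\nu$ are nonnegative at $\xi$, so $\Re\ip{R(\psi)}\xi\ge\ip{R_0(p)}\xi$. Since $p$ is bounded by Step~1 and $R_0$ is smooth,
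\[
\delta'\ge\ip{R_0(p)-R_0(\tilde p)}\xi\ge-\kappa\delta .
\]
Thus $\psi(t,u)$ stays in a compact subset of $\cU^\circ$ for $t<t_*(u)\wedge T$. As $T$ is arbitrary, $t_*(u)=\infty$.
\end{proof}

\subsection{Existence and Uniqueness}

\begin{proposition}\label{p:exist}
Let the parameter set be admissible. Then the Feller process of Proposition~\ref{p:feller} is affine and has the properties in Theorem~\ref{t:main}\textup{(ii)}. It is the only affine process with this parameter set.
\end{proposition}

\begin{proof}
By Propositions~\ref{p:feller} and~\ref{p:global}, \eqref{e:tf} holds on $\re_+\times\cU^\circ$. Let $u\in\cU$ and $p\in\ri C^*$. The points $u_k=u+p/k$ form a bounded subset of some $\cU^\circ\cap\cU_m$. By Proposition~\ref{p:global} and the continuity of $F,R$ on $C^*+\im V$, the solutions starting at $u_k$ are bounded and uniformly Lipschitz on compact time intervals. A subsequence converges locally uniformly to a solution $(\phi,\psi)(\cdot,u)$ of \eqref{e:ric}. By dominated convergence it satisfies \eqref{e:tf}.

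In particular, $P_te_u(x)$ is continuous in $t$ and has no zeros. By L\'evy's continuity theorem, $t\mapsto p_t(x,\cdot)$ is weakly continuous. So $P_te_u(x)$ is jointly continuous on the convex set $\re_+\times\cU_m$, and has a continuous logarithm there that equals $-\ip ux$ at $t=0$. By continuity in $t$, this logarithm is $-\phi(t,u)-\ip{\psi(t,u)}x$. Hence $\phi$ and $\psi$ are continuous on $\re_+\times\cU_m$, and the process is affine.

Consider another affine process with the same parameter set, and let $u\in\cU^\circ$. The set $\cU^\circ$ is relatively open in $\cU$, and solutions of \eqref{e:ric} in it are unique. By Theorem~\ref{t:reg} the two transforms agree for $t<\sigma(u)$. Ours has no zeros, so continuity forces $\sigma(u)=\infty$. The transforms on $p+\im V$ determine the kernels.
\end{proof}

\section{A Normal Form for the State Space}\label{s:form}

\begin{proof}[Proof of Theorem~\ref{t:form}]
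\emph{Step 1: the model.} Consider \eqref{e:model}. For $w\in\mathring D_0$ write $\Sigma=\Sigma(w)$, and define $\tilde y\in J$ by
\[
\ip{\tilde y}{g}=\ip yg-\tfrac14\ip z{\rho(g)\Sigma^{-1}z},\qquad g\in J .
\]
Completing the square gives
\begin{equation}\label{e:square}
\ip v{a(x)v}=\ip{\tilde y}{g^2}+\big|\Sigma^{1/2}\big(h+\tfrac12\rho(g)\Sigma^{-1}z\big)\big|^2 .
\end{equation}
So $a(x)\succeq0$ if and only if $\tilde y\in K_J$. In particular, the closed convex set $D$ has non-empty interior. The flow of $a(x)v$ is given by
\[
\ip{\dot y}{g'}=\ip y{g\circ g'}+\tfrac12\ip z{\rho(g')h},\qquad\dot z=\tfrac12\rho(g)^\top z+\Sigma h,\qquad\dot w=0 .
\]
The operators $\rho(g)\Sigma^{-1}$ are symmetric, and $\rho(g)\rho(g')+\rho(g')\rho(g)=2\rho(g\circ g')$. It follows that $\frac{d}{ds}\tilde y=g\circ\tilde y$. By (J2), the flow preserves the part of $D$ over $\mathring D_0$, which is dense in $D$. Hence $a$ is tangent to $D$.

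\emph{Step 2: the algebra.} Now let $a$ be tangent to a set $D$ that contains no line, so that $\cW$ consists of all affine functions. Since $a\succeq0$ on $D$, the set $\mathcal Z=\{f:f^2=0\}$ is the annihilator of $\cW$.

Let $g\in\mathcal P\cap\cR$, and decompose it as in (C1). As $\tau(g)=0$, Proposition~\ref{p:tau} shows that each summand lies in $\mathcal Z$. Thus $\mathcal P\cap\cR\subset\mathcal Z$, and by polarization $\cR\circ\cR\subset\mathcal Z$.

Lift the unit of $\cW/\cR$ to an idempotent $e$, with Peirce decomposition $\cW=\cW_1\oplus\cW_{1/2}\oplus\cW_0$; see (J3). Then $\cW_{1/2}+\cW_0\subset\cR$ and $\mathcal Z\subset\cW_0$. If $g\in\cW_1\cap\cR$, then $g^2\in\cW_1\cap\mathcal Z=0$, so $g\in\mathcal Z\cap\cW_1=0$. Hence $J=\cW_1\cong\cW/\cR$ is Euclidean, and $\cR=\cW_{1/2}\oplus\cW_0$. If $g\in\cW_0$, then $\Lambda_gJ=0$ and $\Lambda_g\cR\subset\mathcal Z$. So $\Lambda_g^2=0$, and $\Lambda_g=0$ by Lemma~\ref{l:basic}(i). Therefore $\cW_0=\mathcal Z$.

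Put $V_{1/2}=\cW_{1/2}$ and $\rho(g)=2\Lambda_g|_{V_{1/2}}$. For $g\in J$ and $h\in V_{1/2}$, the linearized Jordan identity (J3) for $e,g,h$ reads $[\Lambda_e,\Lambda_{g\circ h}]=\frac12[\Lambda_g,\Lambda_h]$. Applied to $g$ and to $h'\in V_{1/2}$, it gives
\[
2g\circ(g\circ h)=g^2\circ h,\qquad(g\circ h)\circ h'=h\circ(g\circ h').
\]
The first identity says that $\rho(g^2)=\rho(g)^2$.

Write $\cW_0=\re1\oplus V_0$, and choose scalar products on $V_{1/2}$ and $V_0$. Define affine coordinates $(y,z,w)$ on $V$ by
\[
(g+h+k)(x)=\ip yg+\ip zh+\ip wk,\qquad g\in J,\ h\in V_{1/2},\ k\in V_0 .
\]
Define $\Sigma$ by $\ip h{\Sigma(w)h'}=(h\circ h')(x)$. The second identity above says that $\Sigma(w)\rho(g)$ is symmetric. Expanding $(g+h+k)^2$ shows that $a$ has the form \eqref{e:model}. Both $\tau$ and $\Tr\Lambda$ vanish on $\cR$. On $J$ we have $\tau=\tr$ and $\Tr\Lambda_g=\Tr L(g)+\frac12\Tr\rho(g)$. This gives the formula for $b_a$.

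\emph{Step 3: the set.} Let $D_0$ be the closure of the projection of $D$ to $V_0$. For $0\ne h\in V_{1/2}$, the affine function $\ip h{\Sigma(w)h}$ is non-zero and nonnegative on $D_0$. So $\Sigma$ is positive definite on $\mathring D_0$.

Fix $w\in\mathring D_0$. The fiber $D_w$ of $D$ over $w$ has non-empty interior in $J\times V_{1/2}$, and by \eqref{e:square} it lies in $\{\tilde y\in K_J\}$. At each point of the connected open set $\Omega=\{\tilde y\in\mathring K_J\}$, the vectors $a(x)v$ span $J\times V_{1/2}$, again by \eqref{e:square}. By \eqref{e:flow}, $D_w\cap\Omega$ is open in $\Omega$. It is also closed in $\Omega$ and non-empty. Hence $D_w=\{\tilde y\in K_J\}$. So $D$ agrees with the set in \eqref{e:model} over $\mathring D_0$, and taking closures finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nondeg}]
Let $a$ belong to an affine process on $D$, with $a(x_*)$ invertible for some $x_*\in D$. Since $a$ is affine and positive semidefinite on $\hD$, it is invertible throughout the interior of $\hD$. By \eqref{e:flow}, every point of $D$ at which $a$ is invertible is an interior point of $D$. So the intersection of $D$ with the interior of $\hD$ is non-empty, open and relatively closed. Hence $D=\hD=(D\cap W)\times H$.

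The compression of $a$ to $W$ is tangent to $D\cap W$ and is invertible somewhere. Theorem~\ref{t:form} therefore applies with $V_0=0$, and we may normalize $\Sigma=I$. By \eqref{e:square}, $D$ has the stated form.

Conversely, on such a set take the coefficient \eqref{e:model}, with $\Sigma=I$, on the first factor and the identity on $\re^l$. The resulting $a$ is tangent and is invertible in the interior. By Theorem~\ref{t:convex}, $(a,b_a,0,0)$ is admissible, and Theorem~\ref{t:main} provides the process.
\end{proof}

\appendix

\section{Facts on Jordan Algebras}\label{s:app}

A Jordan algebra is a commutative algebra whose multiplication operators satisfy $[\Lambda_h,\Lambda_{h^2}]=0$. Our algebras are real and finite-dimensional, and need not have a unit. A Jordan algebra is Euclidean if it has a unit and an associative scalar product. For (J1) and (J3) see \citet[Chapter~IV]{schafer}, and for (J2) see \citet[Chapters~III and~IV]{fk}.

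\begin{enumerate}
\item[(J1)] The form $\Tr\Lambda_{f\circ g}$ is associative. Its null space is the radical, that is, the largest ideal consisting of nilpotent elements. The quotient by the radical has a unit or is zero.
\item[(J2)] In a Euclidean Jordan algebra $J$, the trace $\tr$ is a linear form that equals $1$ on primitive idempotents. The cone $K_J$ of squares is self-dual, and $y\in\mathring K_J$ if and only if $\ip y{g^2}>0$ for all $g\ne0$. For every $g\in J$ we have $e^{L(g)}K_J=K_J$.
\item[(J3)] The linearized Jordan identity is
\[
[\Lambda_f,\Lambda_{g\circ h}]+[\Lambda_g,\Lambda_{h\circ f}]+[\Lambda_h,\Lambda_{f\circ g}]=0 .
\]
Idempotents lift modulo the radical. For an idempotent $e$, the algebra is the direct sum of the eigenspaces $\cW_1,\cW_{1/2},\cW_0$ of $\Lambda_e$. Here $\cW_1$ and $\cW_0$ are subalgebras, $\cW_1\circ\cW_0=0$, and $\cW_1\circ\cW_{1/2}\subset\cW_{1/2}$.
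\end{enumerate}

\end{document}
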